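\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Arithmetic of universal covers in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global field of characteristic $p>0$. We prove that the local-global principle of Rumely and Moret-Bailly remains true when the field extension is required to be unramified outside one prescribed place. We also prove that the universal \'etale cover of a normal affine variety of characteristic $p$, of any dimension, has an ample function field. As applications we obtain a diamond theorem for function fields of arbitrary dimension, and we solve embedding problems with local conditions on open subgroups of arithmetic fundamental groups. The proofs deform a finite multisection of a smooth morphism into a finite \'etale one, one equation at a time.
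\end{abstract}
\maketitle

\section{Introduction}
Wild ramification at infinity gives an affine variety of characteristic $p>0$ a very large supply of \'etale covers. Much of what is known about its fundamental group can be read as saying that some problem becomes solvable on one of these covers.

Let $X$ be a normal connected variety with function field $K$. Let $K^{un}$ be the function field of its universal \'etale cover, so that $\pi_1(X)=\Gal(K^{un}/K)$. Subgroups of profinite groups are always closed, and $\Gal(F)$ is the absolute Galois group of a field $F$.

Suppose first that $X$ is a smooth affine curve over an algebraically closed field of characteristic $p$. Harbater and Stevenson \cite{HS} show that each finite embedding problem for $\pi_1(X)$ is properly solvable on a finite \'etale cover. Bary-Soroker and Kumar \cite{BK} show that a cover of degree $p$ suffices, and deduce a diamond theorem for the subgroups of $\pi_1(X)$. In any dimension, Achinger \cite{Achinger} shows that on an affine scheme of characteristic $p$ finite \'etale covers kill the higher cohomology of finite local systems. Solutions of an embedding problem are given by points of a suitable smooth scheme. So behind these results lies a more general question: \emph{which varieties have a point over $K^{un}$?} We answer it for smooth varieties when $X$ is an affine curve over a finite field or over $\overline{\FF}_p$, and we give a partial answer in every dimension.

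The model for such an answer is Rumely's local-global principle \cite{Rumely}, as extended by Moret-Bailly \cite{MB} and by Green, Pop and Roquette \cite{GPR}. It produces points over a finite extension of a global field, with prescribed behavior at finitely many places. It gives no control of the ramification at the remaining places. We show that in positive characteristic all places but one can be controlled.

Let $K$ be a global field of characteristic $p$. For a place $v$, let $K_v$ be the completion and $K_v^{ur}$ its maximal unramified extension. For disjoint sets of places $S$ and $T$, let $K_S^T$ be the maximal separable extension of $K$ that is unramified outside $S$ and totally split at $T$.

\begin{theorem}\label{thm:main}
Let $K$ be a global field of characteristic $p>0$, let $S$ be a nonempty set of places, and let $T$ be a finite set of places disjoint from $S$. For a smooth geometrically irreducible $K$-variety $V$ the following are equivalent:
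\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item $V(K_S^T)\neq\emptyset$.
\item $V(K_v)\neq\emptyset$ for all $v\in T$, and $V(K_v^{ur})\neq\emptyset$ for all $v\notin S\cup T$.
\end{enumerate}
If they hold, then $V(K_S^T)$ is Zariski dense in $V$.
\end{theorem}

When $T$ is empty and $S$ is the set of places at infinity of an affine curve $C$, the field $K_S^T$ is $K^{un}$, both for $C$ and for the corresponding curve over $\overline{\FF}_p$. For example, a curve of any genus over $\FF_p(t)$ with one smooth rational point has infinitely many points over extensions ramified only at $\infty$. Every element of the Tate--Shafarevich group of an abelian variety over $\FF_p(t)$ is split by such an extension.

A field $F$ is \emph{ample}, or \emph{large} \cite{Pop96}, if every smooth $F$-curve with a rational point has infinitely many. These are the fields to which the method of patching applies \cite{Jarden}. The standard examples are PAC fields, fields defined by finitely many local conditions, and fraction fields of henselian domains \cite{Pop96,Pop10}; see \cite{BF} for a survey. Theorem~\ref{thm:main}, applied over the finite subextensions of $K_S^T/K$, shows that $K_S^T$ is ample. Ampleness of $K^{un}$ holds much more generally.

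\begin{theorem}\label{thm:ample}
Let $X$ be a normal connected variety over a field $k$.
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item\label{part:a} If $X$ is affine and $k$ has positive characteristic, then $K^{un}$ is ample.
\item\label{part:b} Conversely, assume that $k$ is algebraically closed, $X$ is a curve, and $K^{un}$ is ample. Then $X$ is affine and $k$ has positive characteristic.
\end{enumerate}
\end{theorem}

This gives a counterpart of \cite[Theorem 1.1]{BK} for absolute Galois groups in every dimension.

\begin{corollary}\label{cor:diamond}
Let $X$ be a normal connected affine variety of positive dimension over a field $k$ of characteristic $p>0$. Let $M$ be a subgroup of the kernel of $\Gal(K)\to\pi_1(X)$. Suppose that $M_1\cap M_2\leq M$ for two normal subgroups $M_1,M_2$ of $\Gal(K)$, neither of which is contained in $M$. Then every finite split embedding problem for $M$ is properly solvable. The same holds for every proper open subgroup of the kernel.
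\end{corollary}

For countable $k$ this says that these groups are semi-free in the sense of \cite{BHH}. We do not decide whether $\Gal(K)$ itself has this property when $\dim X\geq2$.

Theorem~\ref{thm:main} follows from a geometric statement about integral points. Let $C=\spec R$ be a smooth connected affine curve over a finite field, with function field $K$, and let $\infty$ be a place of $K$ outside $C$. A \emph{smooth Skolem problem} over $C$ consists of
\begin{enumerate}
\item a smooth separated surjective morphism of finite type $V\to C$, with geometrically irreducible generic fiber;
\item a finite set $\Sigma$ of places outside $C\cup\{\infty\}$;
\item for each $v\in\Sigma$, a finite Galois extension $L_v/K_v$ and a nonempty open $\Gal(L_v/K_v)$-stable subset $\Omega_v\subseteq V(L_v)$.
\end{enumerate}
A finite $R$-algebra $A$ is \emph{split} if $A\otimes_RL_v$ is a product of copies of $L_v$ for every $v\in\Sigma$. A \emph{solution} is a split finite faithfully flat $R$-algebra $A$ with a $C$-morphism $\spec A\to V$ that takes all $L_v$-points into $\Omega_v$, for every $v\in\Sigma$. Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB} says that there is a solution in which $A$ is a domain.

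\begin{theorem}\label{thm:skolem}
Every smooth Skolem problem over $C$ has a solution for which $\spec A\to C$ is a connected finite \'etale Galois cover.
\end{theorem}

One consequence is an arithmetic form of the theorem of Harbater and Stevenson, with local conditions. For each place $v$ fix a decomposition map $\iota_v\colon\Gal(K_v)\to\pi_1(C)$.

\begin{corollary}\label{cor:EP}
Let $\Pi=\pi_1(C)$, and let $\mu\colon\Pi\to G$ and $\alpha\colon\Gamma\to G$ be epimorphisms with $\Gamma$ finite. Let $\Sigma$ be a finite set of places different from $\infty$. For $v\in\Sigma$ let $\phi_v\colon\Gal(K_v)\to\Gamma$ be a homomorphism with $\alpha\phi_v=\mu\iota_v$, unramified if $v\in C$. Then there are an open normal subgroup $\Pi^o$ of $\Pi$ and an epimorphism $\phi\colon\Pi^o\to\Gamma$ such that:
\begin{enumerate}
\item $\alpha\phi=\mu|_{\Pi^o}$.
\item For $v\in\Sigma$, every $\Pi$-conjugate $\iota$ of $\iota_v$ takes values in $\Pi^o$, and $\phi\iota$ is $\Gamma$-conjugate to $\phi_v$.
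\end{enumerate}
\end{corollary}

In contrast to \cite{BK}, we obtain no bound on the index of $\Pi^o$. The hypotheses of Theorem~\ref{thm:main} are sharp in two respects. The ramification at $S$ cannot be required to be tame (Proposition~\ref{pro:tame}). The principle also fails over every algebraically closed constant field of characteristic $p$ other than $\overline{\FF}_p$ (Proposition~\ref{pro:constants}).

The proof of Theorem~\ref{thm:skolem} starts from Moret-Bailly's solution and has three ingredients. First, after gluing two copies of that solution, we cut it out by $n$ equations in a scheme \'etale over $\Aff^n_C$. This is modeled on Ferrand's doubling construction and on Voevodsky's framed correspondences. Second, we replace the equations, one after another, by equations of the form ``\'etale coordinate plus $p$-th powers''. Adding $p$-th powers to make an \'etale map finite is a device of Abhyankar and Katz, developed by Kedlaya \cite{Kedlaya} and Achinger \cite{Achinger}. To use it over a base we need a relative normalization lemma. Third, we choose the $p$-th powers so that at the places of $\Sigma$ the new equation approximates a totally split polynomial with constant derivative. The second ingredient alone gives Theorem~\ref{thm:ample}\eqref{part:a}.

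\section{\'Etale solutions of Skolem problems}
Let $C=\spec R$, $\infty$, $\Sigma$ and the fields $L_v$ be as above, with $\Sigma\neq\emptyset$. Put $K_\Sigma=\prod_{v\in\Sigma}K_v$. The place $\infty$ enters through two facts. By strong approximation, $R$ is dense in $K_\Sigma$. Moreover, there is
\begin{equation}\label{eq:lambda}
\lambda\in R^\times\quad\text{with}\quad|\lambda|_v<1\ \text{ for all }v\in\Sigma.
\end{equation}
Indeed, some divisor $a\sum_{v\in\Sigma}v-b\,\infty$ with $a,b>0$ has degree zero, and the group of divisor classes of degree zero is finite.

A \emph{frame of length $n$} is a smooth $R$-algebra $B$ with elements $t_1,\ldots,t_n$ and $f_1,\ldots,f_n$ such that
\begin{enumerate}
\item $dt_1,\ldots,dt_n$ is a basis of $\Omega^1_{B/R}$;
\item the algebra $A=B/(f_1,\ldots,f_n)$ is finite over $R$ and split, and $A\otimes_RK\neq0$.
\end{enumerate}
We call $A$ the \emph{support} of the frame. A frame of length $0$ is a nonzero split finite \'etale $R$-algebra. Most of this section is devoted to the following statement.

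\begin{proposition}\label{pro:frame}
Let $B$ be a frame of length $n\geq1$ with support $A$. For $v\in\Sigma$ let $U_v$ be an open subset of $(\spec B)(L_v)$ containing $(\spec A)(L_v)$. Then there are a frame $B'$ of length $n-1$, with support $A'$, and an $R$-algebra homomorphism $B\to B'$ that takes $(\spec A')(L_v)$ into $U_v$ for every $v\in\Sigma$.
\end{proposition}

\subsection{Finite neighborhoods}
In the next two lemmas $R$ may be any noetherian ring. The stabilization argument in the first one is the classical one from Zariski's theory of linear systems.

\begin{lemma}\label{lm:normalization}
Let $D$ be a finitely generated $R$-algebra, and let $f\in D$ be such that $D/fD$ is finite over $R$. For every sufficiently large $m$ there are $g\in1+fD$ and a unit $\eta$ of $D_g$, with $\eta\in 1+fD_g$, such that $D_g$ is finite over $R[\eta f^m]$.
\end{lemma}

\begin{proof}
Put $W=\spec D$ and $Y=\spec D/fD$. The morphism $f\colon W\to\Aff^1_R$ is quasi-finite at the points of $Y$. The quasi-finite locus is open, so after inverting an element of $1+fD$ we may assume that $f$ is quasi-finite. By Zariski's main theorem, $W$ is open in a scheme $\overline W$ that is finite over $\PP^1_R$. As $Y$ is finite over $R$, it is closed in $\overline W$.

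Glue the trivial line bundles on $W$ and $\overline W\smallsetminus Y$ by the unit $f$ on $W\smallsetminus Y$. We get a line bundle $\mathcal L$ with a section $\sigma$, equal to $f$ on $W$ and invertible outside $Y$. Let $\mathcal I$ be the ideal of the reduced closed subscheme $\overline W\smallsetminus W$, and put $\mathcal F_m=\mathcal I\otimes\mathcal L^m$. The kernel of $\sigma\colon\mathcal F_{m-1}\to\mathcal F_m$ is a coherent $\mathcal O_Y$-module, and the cokernel is $\mathcal O_Y$. Since $Y$ is affine, neither has higher cohomology. Hence there is an exact sequence
\[
H^0(\overline W,\mathcal F_m)\to D/fD\to H^1(\overline W,\mathcal F_{m-1})\to H^1(\overline W,\mathcal F_m)\to0 .
\]
The modules $H^1(\overline W,\mathcal F_m)$ are successive quotients of one finitely generated $R$-module. So the map between them is bijective for all large $m$. For such $m$ there is $\tau\in H^0(\overline W,\mathcal F_m)$ whose restriction $g$ to $W$ lies in $1+fD$.

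The sections $\sigma^m$ and $\tau$ of $\mathcal L^m$ have no common zero, so they define a proper morphism $\overline W\to\PP^1_R$. Since $\tau$ vanishes outside $W$, the locus $\tau\neq0$ is $\spec D_g$. Thus $f^m/g\colon\spec D_g\to\Aff^1_R$ is proper and affine, hence finite.
\end{proof}

\begin{lemma}\label{lm:dominant}
Let $D$ be an $R$-algebra that is finite over $R[u]$ for some $u\in D$, and let $E\subseteq D$ be a finitely generated $R$-submodule. There is $\kappa\geq1$ such that for all $e\geq\kappa$ and all
\[
w\in u^e+\sum_{i=0}^{e-\kappa}Eu^i
\]
the following hold.
\begin{enumerate}
\item Let $D\to F$ be a homomorphism to a field with a valuation $\nu$ that is nonnegative on $R$. Then $\min(\nu(w),0)=e\min(\nu(u),0)$.
\item $D$ is finite over $R[w]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose generators of $E$ and a monic equation over $R[u]$ for each of them. Let $\kappa$ exceed the degrees in $u$ of all the coefficients. If $\nu(u)\geq0$, then $\nu$ is nonnegative on $D$. If $\nu(u)<0$, the equations give $\nu(b)\geq(\kappa-1)\nu(u)$ for all $b\in E$. Then $\nu(w-u^e)\geq(e-1)\nu(u)>e\nu(u)$. This proves (1).

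By (1), a valuation that is nonnegative on $R[w]$ is nonnegative on $D$. By the valuative criterion, $w\colon\spec D\to\Aff^1_R$ is proper, hence finite.
\end{proof}

\subsection{Split polynomials with constant derivative}
Additive polynomials have constant derivative. However, the derivative of a monic additive polynomial with distinct rational roots is a $(p-1)$-th power up to sign. We need the other classes as well.

\begin{lemma}\label{lm:split}
Let $F$ be a local field of characteristic $p$, let $\delta\in F^\times$, let $r\geq1$, and put $N=(p+1)p^r$. For every sufficiently small $\theta\in F^\times$ there is a polynomial
\begin{equation}\label{eq:Q}
Q(x)=x^{pN}+\sum_{j=0}^{N-p^{r-1}}q_jx^{pj}+\theta^{p-1}\delta x,\qquad q_j\in F,
\end{equation}
with $pN$ distinct roots in $F$.
\end{lemma}

\begin{proof}
Let $\Lambda\subseteq F$ be an $\FF_p$-subspace of dimension $r$, and put $\Psi(x)=\prod_{l\in\Lambda}(x-l)$. This polynomial is additive and $\Psi'$ is a nonzero constant. By Hensel's lemma $\Psi(F)$ is an open subgroup of $F$. Put $\delta_1=\delta/\Psi'$.

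Choose $b\in\delta_1(F^\times)^{p-1}$ and $\beta$ with $0<|\beta|<|b|$, both in $\Psi(F)$. The polynomial
\[
H(x)=x\bigl((x-b)^p-\beta^{p-1}(x-b)\bigr)
\]
has the $p+1$ distinct roots $0$ and $b+i\beta$, $i\in\FF_p$. They all lie in $\Psi(F)$. We have
\[
H'(0)=-b^p\bigl(1-(\beta/b)^{p-1}\bigr),\qquad H'(b+i\beta)=-b\beta^{p-1}(1+i\beta/b).
\]
Principal units are $(p-1)$-th powers. Hence $-\delta_1/H'(a)^p$ is a $(p-1)$-th power for each root $a$ of $H$. So $H'(a)^pz^p+\delta_1z$ has $p$ distinct roots in $F$.

By interpolation there is $h\in F[x]$ of degree at most $p$ with $h(a^p)=a$ for each root $a$ of $H$. Put
\[
Q_1(x)=H(x)^p+\theta^{p-1}\delta_1\bigl(x-h(x^p)\bigr).
\]
This is monic of degree $p(p+1)$. For each root $a$ of $H$,
\[
\theta^{-p}Q_1(a+\theta z)\longrightarrow H'(a)^pz^p+\delta_1z\qquad(\theta\to0)
\]
coefficientwise. By Hensel's lemma, for small $\theta$ the polynomial $Q_1$ has $p$ distinct roots in $F$ close to each $a$. So it has $p(p+1)$ distinct roots in $\Psi(F)$.

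Therefore $Q=Q_1\circ\Psi$ is monic of degree $pN$ and has $pN$ distinct roots in $F$. Its derivative is $\theta^{p-1}\delta$, so $Q-\theta^{p-1}\delta x\in F[x^p]$. Finally, $\deg(Q_1-x^{p(p+1)})\leq p^2$ and $\deg(\Psi^p-x^{p^{r+1}})\leq p^r$. These give $\deg(Q-x^{pN})\leq pN-p^r$, so $Q$ has the form \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:frame}]
Since $A$ is split, $A_K=A\otimes_RK$ is an \'etale $K$-algebra. Let $d\geq1$ be its dimension. The differentials $df_1,\ldots,df_n$ form a basis of $\Omega^1_{B/R}\otimes_BA_K$, so $dt_i=\sum_jJ_{ij}\,df_j$ with $J\in\mathrm{GL}_n(A_K)$. The first column of $J$ is nonzero in each field factor of $A_K$, and $R$ is infinite. After adding a suitable $R$-linear combination of $t_2,\ldots,t_n$ to $t_1$, we may therefore assume that
\[
\delta=J_{11}\in A_K^\times .
\]

\emph{Step 1: the relative curve.} Put $f=f_1$ and $D=B/(f_2,\ldots,f_n)$. Apply Lemma~\ref{lm:normalization} with $m$ a power of $p$. Inverting an element of $1+fB$ does not change the support. So we may assume that $D$ is finite over $R[u]$, where $u=\eta f^m$ and $\eta\in1+fB$ is invertible in $D$. For $j=mj_1+j_0$ with $j_1\geq 0$ and $0\leq j_0<m$, put
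\[
h_j=u^{j_1}f^{j_0}\in f^j(1+fB).
\]
Choose $b_1,\ldots,b_d\in B$ that map to a $K$-basis of $A_K$. As $A_K$ is \'etale, $b_1^p,\ldots,b_d^p$ also map to a basis. Let $E\subseteq D$ be the $R$-module generated by $t_1$ and the elements $b_l^pf^{pj_0}$ with $1\le l\le d$ and $0\leq j_0<m$. Let $\kappa$ be given by Lemma~\ref{lm:dominant}. Choose $r$ with $p^{r-1}\geq m\kappa$, and put $N=(p+1)p^r$ and $e=pN/m$. Then $m$ divides $N$, and $h_N^p=u^e$.

\emph{Step 2: the new equation.} The ring $A_\Sigma=A\otimes_RK_\Sigma$ is a finite product of local fields. Let $\theta$ be a high power of the unit $\lambda$ of \eqref{eq:lambda}. By Lemma~\ref{lm:split} there is $Q\in A_\Sigma[x]$ of the form \eqref{eq:Q} that has $pN$ distinct roots in each of these fields. We fix $\theta$ and $Q$. In $A_\Sigma$ write
\[
q_j=\sum_lq_{jl}b_l^p,\qquad t_1=\sum_l\tau_lb_l^p,\qquad q_{jl},\tau_l\in K_\Sigma .
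\]
Let $\rho$ be another power of $\lambda$, which will tend to $0$. By density, choose $a_{jl},a_l\in R$ with
\[
|a_{jl}-q_{jl}|_v\leq|\rho|_v^2,\qquad|a_l-\tau_l|_v\leq|\rho|_v^2\qquad(v\in\Sigma).
\]
Put $c_j=\sum_la_{jl}b_l^p$ and $c=\sum_la_lb_l^p$, and define
\[
w=h_N^p+\sum_{j=0}^{N-p^{r-1}}\rho^{p(N-j)}c_jh_j^p+\theta^{p-1}\rho^{pN-1}(t_1-c)\in B .
\]
Let $B'=B/wB$ and $A'=B'/(f_2,\ldots,f_n)=D/wD$.

We have $dw=\theta^{p-1}\rho^{pN-1}dt_1$, and the coefficient is a unit of $R$. So $(w,t_2,\ldots,t_n)$ is an \'etale morphism $\spec B\to\Aff^n_R$. Hence $B'$ is smooth over $R$, and $dt_2,\ldots,dt_n$ is a basis of $\Omega^1_{B'/R}$.

For $j\leq N-p^{r-1}$ the image of $c_jh_j^p$ in $D$ lies in $Eu^{pj_1}$, and $pj_1\leq e-p^r/m\leq e-\kappa$. The image of $t_1-c$ lies in $E$. Thus Lemma~\ref{lm:dominant} applies to $w$, and $A'$ is finite over $R$.

\emph{Step 3: local zeros.} Let $v\in\Sigma$, and let $P$ be one of the $d$ points of $(\spec A)(L_v)$. The functions $f_1,\ldots,f_n$ are local coordinates at $P$. So there is an analytic arc $z\mapsto P(z)$ in $(\spec D)(L_v)$ with $P(0)=P$ and $f(P(z))=z$. Along it each element of $B$ is a convergent power series in $z$, and
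\[
h_j=z^j(1+O(z)),\qquad b_l^p=b_l(P)^p+O(z^p),\qquad t_1=t_1(P)+\delta(P)z+O(z^2).
\]
The elements $a_{jl}$ and $a_l$ stay bounded at $v$ as $\rho\to0$. Hence, with bounds independent of $\rho$,
\[
c_j=q_j(P)+O(\rho^2)+O(z^p),\qquad t_1-c=\delta(P)z+O(\rho^2)+O(z^2).
\]
Let $Q_P\in L_v[x]$ be the image of $Q$ under $P$. Substituting $z=\rho x$ gives
\[
\rho^{-pN}w(P(\rho x))=Q_P(x)+O(\rho)
\]
in the Gauss norm of any fixed disc. The polynomial $Q_P$ has $pN$ simple roots in $L_v$. By Hensel's lemma, for small $\rho$ the function $w$ has $pN$ simple zeros on the arc, and these tend to $P$ as $\rho\to0$. So we may fix $\rho$ such that, for every $v\in\Sigma$, the scheme $\spec(A'\otimes_RL_v)$ has $pNd$ distinct reduced $L_v$-rational points lying in $U_v$.

\emph{Step 4: there are no other zeros.} Consider $\spec(D\otimes_R\overline{L}_v)$. It is cut out by $n-1$ equations in a smooth scheme of pure dimension $n$, and $u$ maps it finitely to the affine line. So it has pure dimension one. Let $Z$ be the disjoint union of the smooth complete models of its irreducible components.

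The points at infinity of $Z$ are poles of $u$. Since $\eta$ is invertible, the zeros of $u$ are the $d$ smooth points $P$, each with multiplicity $m$. So the polar divisor of $u$ has degree $md$. By Lemma~\ref{lm:dominant}(1), $w$ is nonconstant on each component of $Z$, and its polar divisor has degree $emd=pNd$. Thus $w$ has at most $pNd$ zeros, and Step 3 found all of them.

It follows that $A'$ is split, that $A'\otimes_RK\neq0$, and that all $L_v$-points of $\spec A'$ lie in $U_v$. So $B'$, with $t_2,\ldots,t_n$ and $f_2,\ldots,f_n$, is the required frame.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:skolem}}
Let $(V,\Sigma,L_v,\Omega_v)$ be a smooth Skolem problem over $C=\spec R$. It is enough to find a solution that is \'etale over $R$. The Galois closure of one of its connected components is then a solution as well.

\subsubsection*{First reduction} We may assume that $\Sigma\neq\emptyset$.

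Indeed, take a closed point $v\in C$. As $V\to C$ is smooth and surjective, $V$ has a point over the valuation ring $O$ of a finite unramified extension $L_v/K_v$. Consider the problem over $C\smallsetminus\{v\}$ with $\Sigma=\{v\}$ and $\Omega_v=V(O)$. An \'etale solution of it is unramified at $v$, so it extends to a finite \'etale cover of $C$. By the choice of $\Omega_v$, the morphism to $V$ extends too.

\subsubsection*{Second reduction} It suffices to find a solution of the form $A=R[t_1,\ldots,t_n]/I$ with $I/I^2$ free of rank $n$ over $A$.

Indeed, lift a basis of $I/I^2$ to $f_1,\ldots,f_n\in I$. By Nakayama's lemma these elements generate $IB_0$, where $B_0$ is obtained from $R[t_1,\ldots,t_n]$ by inverting an element of $1+I$. The scheme $V$ is regular, noetherian and separated. So by the Jouanolou--Thomason device \cite[Proposition 4.4]{Weibel} there is a torsor $V'\to V$ under a vector bundle with $V'$ affine. Since $\spec A$ is affine, $\spec A\to V$ lifts to $V'$.

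A point of a smooth affine $B_0$-scheme with values in $B_0/IB_0$ lifts to an \'etale $B_0$-algebra $B$ with $B/IB=B_0/IB_0$ \cite[Tag 07M7]{Stacks}. Applying this to the base change of $V'$, we obtain a frame $B$ of length $n$ with support $A$, and a morphism $\spec B\to V$ extending $\spec A\to V$. Now apply Proposition~\ref{pro:frame} $n$ times, each time taking for $U_v$ the preimage of $\Omega_v$. The resulting frame of length $0$ is an \'etale solution.

\subsubsection*{Construction of $A$} By Moret-Bailly's theorem there is a solution $R_1$ that is a domain. After normalizing, we may assume that it is a Dedekind domain. The $R_1$-module $\Hom_R(R_1,R)$ is invertible, so it is isomorphic to a nonzero ideal $\mathfrak b$ of $R_1$. Put
\[
A=\{(x,y)\in R_1\times R_1\mid y-x\in\mathfrak b\}.
\]
This is a finite flat $R_1$-algebra with $A\otimes_RK=(R_1\otimes_RK)^2$. So $A$ is again a solution, via $\spec A\to\spec R_1\to V$.

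Where $\mathfrak b$ is generated by an element $b$, we have $A=R_1[z]/(z^2-bz)$ with $z=(0,b)$. This shows that $A$ is a local complete intersection over $R_1$. It also shows that $(x,y)\mapsto y-x$ is a basis of the $A$-module
\[
\Hom_{R_1}(A,\mathfrak b)\cong\Hom_R(A,R).
\]
Since $R$ and $R_1$ are regular, $R_1$ is a local complete intersection over $R$, and hence so is $A$.

Write $A=R[t_1,\ldots,t_n]/I$ with $n\geq1$. Then $I/I^2$ is projective of rank $n$, and its determinant is dual to the dualizing module $\Hom_R(A,R)$ \cite[\S\S6.3--6.4]{Liu}. So the determinant is free. Over a noetherian ring of dimension one, a finitely generated projective module of constant rank $n\geq1$ is the sum of its determinant and a free module \cite{Serre}. Therefore $I/I^2$ is free. \qed

\section{Proof of Theorem~\ref{thm:main}}
Let $K$, $S$, $T$ and $V$ be as in the theorem. The field $K_S^T$ embeds over $K$ into $K_v$ for $v\in T$, and into $K_v^{ur}$ for $v\notin S\cup T$. So (i) implies (ii).

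Assume (ii), and fix $\infty\in S$. Choose an affine open subset $C$ of the smooth complete model of $K$ that avoids $T\cup\{\infty\}$, and over which $V$ has a smooth separated surjective model of finite type. Let $\Sigma$ be the set of places outside $C\cup S$. It is finite and contains $T$. For $v\in T$ put $L_v=K_v$. For the other $v\in\Sigma$ choose a finite unramified extension $L_v/K_v$ with $V(L_v)\neq\emptyset$. Put $\Omega_v=V(L_v)$.

Theorem~\ref{thm:skolem} gives a point of $V$ over a finite Galois extension of $K$ that is unramified on $C\cup\Sigma$ and totally split at $T$. This extension lies in $K_S^T$, which proves (i).

By the implicit function theorem, condition (ii) passes to every nonempty open subvariety of $V$. This gives the Zariski density. \qed

\subsection{Proof of Corollary~\ref{cor:EP}}
We adapt the argument of \cite{MB90}. First we enlarge $\Sigma$. For each $\gamma\in\Gamma$, Chebotarev's theorem gives a new closed point $v\in C$ whose Frobenius in $G$ is conjugate to $\alpha(\gamma)$. We add $v$ to $\Sigma$, and let $\phi_v$ be an unramified lift of $\mu\iota_v$ that sends Frobenius to a conjugate of $\gamma$.

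Let $Y\to C$ be the $G$-torsor defined by $\mu$. Let $U\subseteq\Aff^{\Gamma}_{\FF_p}$ be the open set of points with distinct coordinates. The group $\Gamma$ acts freely on $U$. Put $V=(U\times Y)/\Gamma$. This scheme is smooth, affine and surjective over $C$, and its geometric fibers $U/\ker\alpha$ are irreducible. The $\Gamma$-torsor $U\times Y\to V$ lifts the pullback of $Y$.

For $v\in\Sigma$ let $Z_v$ be the $\Gamma$-torsor over $K_v$ defined by $\phi_v$. Let $\Omega_v\subseteq V(K_v)$ be the set of points with fiber isomorphic to $Z_v$. It is open by Krasner's lemma. There is an equivariant map $Z_v\to Y$, and a primitive element of the algebra of $Z_v$ gives an equivariant map $Z_v\to U$. So $\Omega_v$ is nonempty.

Apply Theorem~\ref{thm:skolem} over $C\smallsetminus\Sigma$, with $L_v=K_v$. We get a connected \'etale Galois cover of $C\smallsetminus\Sigma$ that is totally split at $\Sigma$. It carries a $\Gamma$-torsor that lifts $Y$ and is isomorphic to $Z_v$ at every place above $v\in\Sigma$. The cover and the torsor are unramified above $\Sigma\cap C$, so both extend over $C$. They define $\Pi^o$ and a homomorphism $\phi$ satisfying (1) and (2). The image of $\phi$ meets every conjugacy class of $\Gamma$, so it is all of $\Gamma$ by Jordan's lemma. \qed

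\section{Proof of Theorem~\ref{thm:ample}}
\subsection{Affine varieties in characteristic $p$}
Let $X=\spec R$ be normal and connected, of characteristic $p$. If $R$ is finite, then $K^{un}$ is algebraically closed, so we assume that $R$ is infinite. By \cite[Lemma 5.3.1]{Jarden} it suffices to prove the following: if $F\in K^{un}[x,y]$ satisfies $F(0,0)=0$ and $a=F_y(0,0)\neq0$, then $F$ has infinitely many zeros over $K^{un}$.

Replacing $X$ by a connected finite \'etale cover does not change $K^{un}$. So, after clearing denominators, we may assume that $F\in R[x,y]$. Then
\[
G(t,y)=a^{-2}F(a^2t,ay)
\]
lies in $R[t,y]$, and $G(0,y)=yh(y)$ with $h(0)=1$. The algebra
\[
D=R[t,y,(hG_y)^{-1}]/(G)
\]
is \'etale over $R[t]$, and $D/tD=R$. By Lemma~\ref{lm:normalization}, after inverting an element of $1+tD$, we may assume that $D$ is finite over $R[u]$ for some $u$. By Lemma~\ref{lm:dominant}, $D$ is finite over $R[w]$, where $w=u^e+t$ and $e$ is a large multiple of $p$.

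Since $dw=dt$, the morphism $w\colon\spec D\to\Aff^1_R$ is finite \'etale. It is surjective because $D\neq0$. Thus for each $c\in R$ the algebra $D/(w-c)$ is nonzero and finite \'etale over $R$. It gives an $R$-homomorphism $D\to K^{un}$ with $w\mapsto c$. These homomorphisms are distinct, and each is determined by the images of $t$ and $y$. So they give infinitely many zeros of $F$. This proves Part~\eqref{part:a}.

\subsection{Tame covers}
Let $K$ be a function field of one variable over an algebraically closed field $k$ of any characteristic. Let $x_0$ be a place of $K$ and $\pi\in K$ a uniformizer at $x_0$. Let $Y$ be a smooth connected projective $k$-curve, $y_0\in Y(k)$, and $f$ a nonconstant function on $Y$ that is regular outside $y_0$. Let $\ell$ be a prime invertible in $k$. Consider the $K$-curve
\begin{equation}\label{eq:V}
V\colon\quad z^\ell=\pi^\ell+\pi f(y)^{-\ell},\qquad y\in Y\smallsetminus f^{-1}(0),\quad z\neq0 .
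\end{equation}
It is \'etale over $Y_K$, hence smooth, and it has the rational point $(y_0,\pi)$. Away from $y_0$ its equation is $(zf)^\ell=\pi^\ell f^\ell+\pi$, which is an Eisenstein equation at $\pi$. So $V$ is irreducible. Having a smooth rational point, it is geometrically irreducible. Moreover:
\begin{itemize}
\item[$(*)$] Let $L/K$ be a finite separable extension unramified at $x_0$, with smooth complete model $Z$. The morphism $Z\to Y$ defined by a point of $V(L)$ sends all the $[L:K]$ points above $x_0$ to $y_0$.
\end{itemize}
Otherwise $f$ would be integral at such a point, and $(zf)^\ell$ would have valuation $1$ there.

\begin{proposition}\label{pro:tame}
Let $F/K$ be a separable algebraic extension that is unramified at some place $x_0$. Assume that $(g_L-1)/[L:K]$ is bounded above, where $L$ runs over the finite subextensions and $g_L$ is the genus of $L$. Then $F$ is not ample. This applies to every tamely ramified extension with finitely many ramified places.
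\end{proposition}

\begin{proof}
Choose $Y$ such that $g_Y-1$ is positive and exceeds the bound, and let $V$ be the curve \eqref{eq:V}. Suppose that a point of $V(L)$ defines a nonconstant morphism $Z\to Y$. By $(*)$ its separable degree is at least $[L:K]$. The Riemann--Hurwitz formula gives $g_L-1\geq[L:K](g_Y-1)$, a contradiction. So every point of $V(F)$ lies over $y_0$, and $V(F)$ is finite and nonempty.

If $F/K$ is tame and ramified at $s$ places, then $2g_L-2\leq[L:K](2g_K-2+s)$. This gives the last assertion.
\end{proof}

If $X$ is projective or $k$ has characteristic $0$, the proposition applies to $K^{un}$. This proves Part~\eqref{part:b}. \qed

\medskip
The curves \eqref{eq:V} also show why the constant field is restricted in Theorem~\ref{thm:main}.

\begin{proposition}\label{pro:constants}
Let $k$ be an algebraically closed field of characteristic $p$ that is not algebraic over $\FF_p$. Let $X=\Aff^1_k$ and $K=k(t)$. There is a smooth geometrically irreducible $K$-curve that has a point over $k((t-x))$ for every $x\in k$, but no point over $K^{un}$.
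\end{proposition}

\begin{proof}
Let $Y$ be an elliptic curve defined over $\FF_p$, with origin $y_0$. A point $y_1\in Y(k)\smallsetminus Y(\overline{\FF}_p)$ has infinite order. Choose distinct primes $\ell_0,\ell_1\neq p$. For $i=0,1$ let $V_i$ be the curve \eqref{eq:V} formed with $y_i$, $\pi_i=t-i$, $\ell_i$ and a function $f_i$. After adding a constant to $f_i$, we may assume that $f_i(y_{1-i})\neq0$ and that $\pi_i^{\ell_i}+\pi_if_i(y_{1-i})^{-\ell_i}$ does not vanish at $t=1-i$. The curve $V=V_0\times_{Y_K}V_1$ is smooth. It is geometrically irreducible because the two degrees are coprime.

Every unit of $k[[t-x]]$ is an $\ell_0\ell_1$-th power. Hence $V$ has a $k((t-x))$-point above a general point of $Y(k)$ if $x\neq0,1$, and above $y_i$ if $x=i$.

Suppose that $V$ has a point over a subextension of $K^{un}/K$ of degree $d$, with complete model $Z$. By $(*)$ the morphism $Z\to Y$ sends the fibers above $t=0$ and $t=1$ to $y_0$ and $y_1$. These fibers are linearly equivalent, so $dy_1=dy_0=0$. This contradicts the choice of $y_1$.
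\end{proof}

\subsection{Proof of Corollary~\ref{cor:diamond}}
Let $M$ be a subgroup of $\Gal(K^{un})$, the kernel of $\Gal(K)\to\pi_1(X)$, and let $F$ be its fixed field. Algebraic extensions of ample fields are ample \cite[Proposition 1.2]{Pop96}. So $F$ is ample by Theorem~\ref{thm:ample}.

The field $K$ is finitely generated and transcendental over $k$, hence Hilbertian. In the first case of the corollary, $F$ lies in the compositum of two Galois extensions of $K$ but in neither of them. So $F$ is Hilbertian by Haran's diamond theorem \cite{Haran}. In the second case, $F$ is a proper finite separable extension of a Galois extension of $K$. So $F$ is Hilbertian by Weissauer's theorem \cite[Theorem 13.9.1]{FJ}. Over an ample Hilbertian field every finite split embedding problem is properly solvable \cite[Main Theorem B]{Pop96}. \qed

\begin{thebibliography}{99}

\bibitem{Achinger} P.~Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. \textbf{210} (2017), 453--499.

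\bibitem{BF} L.~Bary-Soroker and A.~Fehm, \emph{Open problems in the theory of ample fields}, Geometric and differential Galois theories, S\'emin. Congr., vol.~27, Soc. Math. France, 2013, pp.~1--11.

\bibitem{BHH} L.~Bary-Soroker, D.~Haran, and D.~Harbater, \emph{Permanence criteria for semi-free profinite groups}, Math. Ann. \textbf{348} (2010), 539--563.

\bibitem{BK} L.~Bary-Soroker and M.~Kumar, \emph{Subgroup structure of fundamental groups in positive characteristic}, arXiv preprint, 2011.

\bibitem{FJ} M.~Fried and M.~Jarden, \emph{Field arithmetic}, third ed., Springer, 2008.

\bibitem{GPR} B.~Green, F.~Pop, and P.~Roquette, \emph{On Rumely's local-global principle}, Jahresber. Deutsch. Math.-Verein. \textbf{97} (1995), 43--74.

\bibitem{Haran} D.~Haran, \emph{Hilbertian fields under separable algebraic extensions}, Invent. Math. \textbf{137} (1999), 113--126.

\bibitem{HS} D.~Harbater and K.~Stevenson, \emph{Embedding problems and open subgroups}, Proc. Amer. Math. Soc. \textbf{139} (2011), 1141--1154.

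\bibitem{Jarden} M.~Jarden, \emph{Algebraic patching}, Springer, 2011.

\bibitem{Kedlaya} K.~Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. \textbf{14} (2005), 187--192.

\bibitem{Liu} Q.~Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press, 2002.

\bibitem{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem. II}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 181--194.

\bibitem{MB90} L.~Moret-Bailly, \emph{Extensions de corps globaux \`a ramification et groupe de Galois donn\'es}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 273--276.

\bibitem{Pop96} F.~Pop, \emph{Embedding problems over large fields}, Ann. of Math. (2) \textbf{144} (1996), 1--34.

\bibitem{Pop10} F.~Pop, \emph{Henselian implies large}, Ann. of Math. (2) \textbf{172} (2010), 2183--2195.

\bibitem{Rumely} R.~Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. \textbf{368} (1986), 127--133.

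\bibitem{Serre} J.-P.~Serre, \emph{Modules projectifs et espaces fibr\'es \`a fibre vectorielle}, S\'eminaire Dubreil--Pisot (1957/58), Expos\'e 23.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks project}, \texttt{https://stacks.math.columbia.edu}.

\bibitem{Weibel} C.~Weibel, \emph{Homotopy algebraic $K$-theory}, Algebraic $K$-theory and algebraic number theory, Contemp. Math., vol.~83, Amer. Math. Soc., 1989, pp.~461--488.

\end{thebibliography}

\end{document}
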